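\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathfrak D}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\rot}{rot}

\begin{document}
\title[Coloured Alexander invariants from Heegaard diagrams]{A topological model for the coloured Alexander invariants from any Heegaard diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known intersection models for the coloured Alexander (ADO) invariants start from a braid. We show that every Heegaard diagram of a link gives such a model: the multivariable invariant is a graded intersection of two embedded Lagrangian tori in a configuration space of the Heegaard surface. We deduce that these invariants bound the Thurston norm, with equality on fibred faces. For knots, the model globalises to a series which recovers all coloured Alexander and coloured Jones polynomials. For fibred knots this series converges, which proves that the Gukov--Manolescu series exists and has Laurent polynomial coefficients.
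\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The coloured Alexander invariants $\Phi_N$ of Akutsu, Deguchi and Ohtsuki \cite{ADO} are built from $U_q(sl(2))$ at roots of unity, and $\Phi_2$ is the Alexander polynomial. A topological model expresses a quantum invariant as a graded intersection in a configuration space, as Lawrence \cite{Law} and Bigelow \cite{Big} did for the Jones polynomial.

Building on Ito's trace formula \cite{Ito}, Anghel \cite{A1} gave the first such model for $\Phi_N$. For the closure of a braid with $b$ strands, it pairs two homology classes on a covering of the space of $(b-1)(N-1)$ points in a punctured disc. The classes are produced algebraically, over a localised ring. She later replaced them by explicit Lagrangians \cite{A2,A3}, and treated links with several colours through a state sum of intersections supported on arcs and ovals \cite{A4}. Martel and Willetts \cite{MW} gave a related homological trace formula.

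All these models need a braid. For $N=2$ much more is true: the Alexander polynomial is the graded intersection of the two Heegaard tori of \emph{any} Heegaard diagram of the link \cite{OS}. Anghel and Juh\'asz \cite{AJ} recently connected the braid model with this picture, for $N=2$. The freedom to choose the diagram matters, because a diagram can be adapted to a surface in the link exterior. We prove that the same freedom exists for every $N$.

\subsection*{Description of the topological tools}
Let $L=L_1\cup\dots\cup L_\ell\subset S^3$ be an oriented link with colours $\lambda_i\in\mathbb C$. Fix $N\ge2$ and put
\[
r=N-1,\quad \xi=e^{\pi i/N},\quad q=\xi^2,\quad t_i=\xi^{2\lambda_i},\quad \kappa(t)=\sum_{j=0}^{r}(qt)^{-j}.
\]
The invariant $\Phi_N(L)$ is computed by cutting $L_1$, and is normalised in Section \ref{s:ado}.

\subsection*{I. The diagram}
Let $\HH=(\Sigma,\alpha,\beta,w,z)$ be a multi-pointed Heegaard diagram of $L$. Thus $S^3=U_\alpha\cup U_\beta$ with $\Sigma=\partial U_\alpha$, the families $\alpha$ and $\beta$ have $d$ curves each, and every component of $\Sigma\setminus\alpha$ or $\Sigma\setminus\beta$ is planar and contains one point of $w$ and one of $z$. The link runs from $z$ to $w$ in $U_\alpha$ and back in $U_\beta$. The basepoints on $L_i$ form sets $w_i,z_i$ with $n_i$ elements each. A \emph{generator} $x$ is a subset of $\alpha\cap\beta$ with one point on each curve. It has a Maslov grading $M(x)$ and an Alexander grading $A(x)=(A_1(x),\dots,A_\ell(x))$.

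\subsection*{II. The Lagrangians}
Replace every curve by $r$ parallel copies. The products of these copies are two embedded Lagrangian tori
\[
\T_\alpha,\ \T_\beta\subset \operatorname{Conf}_{rd}(\Sigma)=\operatorname{Sym}^{rd}(\Sigma)\setminus\DD,
\]
where $\DD$ is the diagonal. For each curve $\gamma$ of $\HH$, choose a short transverse arc missing the other curves, and consecutive points $o^0_\gamma,\dots,o^r_\gamma$ on it which are separated by the copies of $\gamma$. Put
\[
O_\gamma=2(o^1_\gamma+\dots+o_\gamma^{r-1})-(r-1)(o^0_\gamma+o^r_\gamma),\qquad O=\sum\nolimits_\gamma O_\gamma .
\]

\subsection*{III. The graded intersection}
Fix a generator $x$. Near each of its points the copies form an $r\times r$ grid. In an oriented chart with $\alpha$ horizontal, take the south-west to north-east diagonal of this grid. This defines $\hat x\in\T_\alpha\cap\T_\beta$. Since $H_1(S^3)=0$, every $\hat y\in\T_\alpha\cap\T_\beta$ is joined to $\hat x$ by a Whitney disc $\varphi$ in $\operatorname{Sym}^{rd}(\Sigma)$, going from $\hat y$ to $\hat x$. We set
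\begin{equation}\label{pairing}
\langle\T_\alpha,\T_\beta\rangle=\sum_{\hat y}\varepsilon(\hat y)\varepsilon(\hat x)\,(-q^{-1})^{\varphi\cdot\DD}\,q^{\,n_O(\varphi)-2n_w(\varphi)}\prod_i t_i^{\,n_{z_i}(\varphi)-n_{w_i}(\varphi)}.
\end{equation}
Here $\varepsilon$ is the intersection sign and $n_p(\varphi)$ is the multiplicity of $\varphi$ at $p$, extended linearly in $p$. We will see that each term is independent of $\varphi$. If $\Sigma$ is a sphere, the exponents are winding numbers and the grading is the monodromy of a local system of Lawrence type.

\subsection*{Topological model}
\begin{theorem}[Topological model from any Heegaard diagram]\label{main}
For every link $L$, every Heegaard diagram $\HH$ of $L$, every generator $x$ and all colours,
\[
\Phi_N(L)\,\kappa(t_1)^{n_1-1}\prod_{i\geq2}t_i^{r/2}\kappa(t_i)^{n_i}
=q^{-M(x)}t^{rA(x)}\Big(\frac{(1-q)^{r}}{N}\Big)^{d}\langle\T_\alpha,\T_\beta\rangle .
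\]
If $\HH$ has no generator, then $\Phi_N(L)=0$.
\end{theorem}

For a doubly pointed diagram of a knot $K$, the left side is $\Phi_N(K)$ and $d$ is the genus of $\Sigma$. One can take $d$ smaller than the bridge number, so the model never needs more particles than that of \cite{A1}. For torus knots and two-bridge knots, whose braid indices are unbounded, $N-1$ particles suffice. Definition \ref{d:Z} gives the right side as a state sum with coefficients in $\Z[\xi]$.

For $\ell\ge2$, the quotient $\Omega_N(L)=\Phi_N(L)/(t_1^{r/2}\kappa(t_1))$ is the multivariable ADO polynomial, a Laurent polynomial which does not depend on the cut. For a real cohomology class $\phi$ of the exterior, let $\wid_\phi$ denote the length of the image of the Newton polytope under $\phi$.

\begin{theorem}[Thurston norm]\label{thurston}
If $\ell\ge2$ and $\Omega_N(L)\ne0$, then for every $\phi$
\[
\wid_\phi\Omega_N(L)\le (N-1)\,\|\phi\|_T .
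\]
If the exterior has a fibred face, then $\Omega_N(L)\neq0$ and equality holds on the cone over that face. All classes in the open cone attain their maximum on the Newton polytope at one and the same vertex, whose coefficient is a power of $q$.
\end{theorem}

The case $N=2$ is McMullen's theorem \cite{Mc}. L\'opez Neumann and van der Veen proved the genus bound and the monicity for fibred links for the one-variable invariants \cite{LV1,LV2,LV3}.

Finally we remove the root of unity. Let $J_n(K;q)$ be the coloured Jones polynomial, with value $1$ on the unknot and $J_2=q^{-1}+q^{-3}-q^{-4}$ on the right-handed trefoil. Let $\Delta_K$ be the symmetric Alexander polynomial, with $\Delta_K(1)=1$.

\begin{theorem}[Globalisation]\label{global}
Let $x$ be a generator of any doubly pointed Heegaard diagram of a knot $K$. The explicit series $G(q,y)\in\Z[q^{\pm1}][[y]]$ of \eqref{G}, and a monomial substitution $y=t^a$ for its variables, give an expression $F=(-q)^{-M(x)}t^{-A(x)}G(q,t^a)$ with the following properties.
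\begin{enumerate}
\item[(a)] At $q=e^{2\pi i/N}$ the series $G$ is rational, and $F=\Phi_N(K;t)/\Delta_K(t^N)$.
\item[(b)] At $q=1+h$ the coefficients of $G$ in $h$ are rational, and $F=\sum_kh^kR_k(t)$ with $R_k\in\Z[t^{\pm1},\Delta_K^{-1}]$. This is the Melvin--Morton--Rozansky expansion: for each $\lambda\in\N$, setting $t=q^\lambda$ gives $J_{\lambda+1}(K;q)$ in $\Z[[h]]$.
\item[(c)] If $K$ is fibred, the diagram and $x$ can be chosen so that the substitution converges to a series $F\in\Z[q^{\pm1}]((t))$. Then (a) and (b) hold for this series, with rational functions expanded at $t=0$.
\end{enumerate}
\end{theorem}

Part (c) proves Park's finiteness conjecture \cite{P1,P2}. It gives, for every fibred knot, the resummation predicted in \cite[Conjecture 1.5]{GM}, together with its expected values at roots of unity \cite{GH}. This was known for the knots which have a convergent inverted state sum, including homogeneous braid closures and fibred knots with at most $12$ crossings \cite{P1,OSSS}; see \cite{PS} for links. We do not prove that $F$ equals the flow loop count of \cite{P2}, and we do not treat links in other $3$-manifolds.

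Several ideas have precedents. The handleslide argument is a form of Kuperberg's argument with Hopf algebra integrals \cite{Ku}, which L\'opez Neumann \cite{LN} applied to sutured manifolds in the involutory case. De Renzi and Martel \cite{DM} used configurations on surfaces to model quantum representations of mapping class groups. The diagrams of Section \ref{s:norm} are a version of Juh\'asz's surface diagrams \cite{J2}. For formulas based on braids or knot projections, analogues of (a) and (b) are in \cite{Ro,W,MW,GW}, and the use of MacMahon's theorem at roots of unity follows \cite{MW}.

\subsection*{Structure of the paper}
Section \ref{s:ado} recalls the invariant. Section \ref{s:states} defines a state sum on a Heegaard diagram, Section \ref{s:lag} identifies it with \eqref{pairing}, and Section \ref{s:inv} proves its invariance. Sections \ref{s:model}, \ref{s:norm} and \ref{s:glob} prove the three theorems.

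\section{The ADO polynomial}\label{s:ado}

\subsection{Quantum numbers}
Write $\xi^a=e^{\pi ia/N}$, $\{a\}=\xi^a-\xi^{-a}$ and $[a]=\{a\}/\{1\}$. We use the quantum Vandermonde and binomial identities, with $v_p=m_p-u_p$:
\begin{gather}
\sum_{\sum u_p=k}\xi^{\pm\sum_{p<p'}(v_pu_{p'}-u_pv_{p'})}\prod_p{m_p\brack u_p}={\sum m_p\brack k},\label{vdm}\\
\sum_{u=0}^k{k\brack u}\xi^{(2u-k)\theta}=\prod_{j=0}^{k-1}\big(\xi^{\theta+j-\frac{k-1}2}+\xi^{-\theta-j+\frac{k-1}2}\big).\label{bin}
\end{gather}
Since $[N-j]=[j]$ and $[N]=0$, we also have
\begin{equation}\label{root}
{r\brack k}=1\quad(0\le k\le r),\qquad {r+k\brack k}=0\quad(1\le k\le r).
\end{equation}

\subsection{The invariant}
We use the ribbon category of weight modules of the unrolled quantum group \cite{CGP1}. The module $V_\lambda$ has basis $v_0,\dots,v_r$, with
\[
Hv_a=(\lambda-2a)v_a,\qquad Ev_a=[\lambda+1-a]v_{a-1},\qquad Fv_a=[a+1]v_{a+1}.
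\]
The pivot is $\xi^{-rH}$ and the $R$-matrix is $\xi^{H\otimes H/2}\sum_{k\le r}\xi^{k(k-1)/2}\frac{\{1\}^k}{[k]!}E^k\otimes F^k$.

Colour $L_i$ by $V_{\lambda_i}$ and cut $L_1$. The resulting $(1,1)$-tangle $T$ acts by a scalar $\langle T\rangle$. At a crossing, let $s$ be the sign, $\lambda$ the upper colour and $\mu$ the lower colour. We define
\begin{equation}\label{frame}
\Phi_N(L)=\langle T\rangle\prod_{\text{crossings}}\xi^{-s(\lambda\mu-r\lambda-r\mu)/2}.
\end{equation}
For equal colours this is the framing correction of \cite{A1}, together with the removal of the scalar $\xi^{\lambda^2/2}$ from the $R$-matrix. For a knot and an integer $0\le\lambda\le r$, one has \cite{CGP2,W}
\begin{equation}\label{jones}
\Phi_N(K;t=q^\lambda)=J_{\lambda+1}(K;q).
\end{equation}

Take a diagram of $L$ whose strands cross at right angles. Mark an edge of $L_1$ having the unbounded region on its left. A \emph{labelling} gives each edge $e$ a label $a_e\in\{0,\dots,r\}$, with label $0$ on the marked edge. At each crossing the upper label must change from $a$ to $a'=a-k$, and the lower one from $b$ to $b'=b+k$, for some $k\ge0$. Put
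\[
X=\lambda-a-a',\qquad Y=\mu-b-b',\qquad \Theta=\sum_e(\lambda_e-2a_e)\operatorname{turn}(e),
\]
where $2\pi\operatorname{turn}(e)$ is the total anticlockwise turning of $e$.

\begin{lemma}[State sum on a link diagram]\label{l:rt}
\[
\langle T\rangle=\xi^{r\lambda_1}\sum_{\text{labellings}}\xi^{r\Theta}\prod_{\text{crossings}}\xi^{sXY/2-kN/2}{b'\brack k}\prod_{j=a'}^{a-1}\{\lambda-j\}.
\]
\end{lemma}
\begin{proof}
The total weight is conserved at each crossing, so rotating a crossing does not change $\Theta$. We may therefore assume that all crossings point upwards, at angles $\pm\pi/4$ from the vertical.

In the Reshetikhin--Turaev sum for the closed diagram, an edge contributes $\xi^{r(\lambda_e-2a_e)\rot(e)}$, where $\rot(e)$ is its integer rotation number. Fixing the label $0$ on the marked edge gives $\xi^{-r\lambda_1}\langle T\rangle$. A crossing contributes ${b'\brack k}\prod_j\{\lambda-j\}$ times $\xi$ to the power
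\[
\tfrac{(\lambda-2a')(\mu-2b')+k(k-1)}2\quad(s=1),\qquad -\tfrac{(\lambda-2a)(\mu-2b)+k(k-1)}2-kN\quad(s=-1).
\]
Both exponents equal $\frac12\big(sXY-kN+srk+k(Y-X)\big)$.

With $g_\lambda(a)=a(\lambda-a)$ we have $k(Y-X)=g_\lambda(a')+g_\mu(b')-g_\lambda(a)-g_\mu(b)$, and these terms cancel around the diagram. The angles $\pm\pi/4$ at the ends of the edges give $\Theta=\sum_e(\lambda_e-2a_e)\rot(e)+\sum sk/2$. This absorbs the terms $srk/2$.
\end{proof}

\section{States and gradings on a Heegaard diagram}\label{s:states}

\subsection{Domains and moves}
A \emph{domain} $D$ is an integer combination of the regions of $\Sigma\setminus(\alpha\cup\beta)$. Its Euler measure $e(D)$ is linear, and equals $\chi-\frac14\#\{\text{corners}\}$ on a region. At a point $p\in\alpha\cap\beta$, let $n_p(D)$ be the average of the four adjacent multiplicities. The \emph{corner chain} is $c(D)=-\partial(\partial_\alpha D)=\partial(\partial_\beta D)$. We say that $D$ goes from $m$ to $m'$ if $c(D)=m-m'$.

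We use the following standard facts \cite{OS,MOS,Li,J1,Z}.

\smallskip\noindent\textbf{(H1)} If $D$ goes from a generator $x$ to a generator $y$, then
\[
M(x)-M(y)=(n_x+n_y+e-2n_w)(D),\qquad A_i(x)-A_i(y)=(n_{z_i}-n_{w_i})(D).
\]

\noindent\textbf{(H2)} Two diagrams of $L$ with the same numbers $n_i$ are related by isotopies, handleslides and genus (de)stabilisations \cite[Proposition 2.15]{J1}. One increases $n_i$ by a \emph{basepoint stabilisation}. Near a point $z^0\in z_i$, this adds points $w',z'$, a small $\alpha$-circle around $w',z'$ and a small $\beta$-circle around $z^0,w'$. The circles meet in two points $y^\pm$, named so that the bigon containing $z'$ goes from $y^+$ to $y^-$.

\smallskip\noindent\textbf{(H3)} A generator which survives a move keeps its absolute gradings. In a genus stabilisation we add the new intersection point to it, and in a basepoint stabilisation we add $y^+$.

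\smallskip
For points $P=(x,y)$ and $P'=(x',y')$ of the plane, put
\[
\sigma(P,P')=\sgn(x-x')\sgn(y-y'),
\]
and extend bilinearly. Let $D$ be a combination of rectangles with horizontal and vertical sides. Let $C(D)$ be the sum of their vertices, with sign $+$ at the south-west and north-east and $-$ at the other two. Checking on one rectangle gives
\begin{equation}\label{planar}
n_P(D)=\tfrac14\sigma(P,C(D)).
\end{equation}
At an intersection of a horizontal $\alpha$-arc and a vertical $\beta$-arc, $C(D)$ agrees with $c(D)$.

\subsection{States}
A \emph{state of level $r$} is a chain $m=\sum m_p\,p$ on $\alpha\cap\beta$, with $m_p\in\N$ and total mass $r$ on each curve. We think of $m_p$ as a number of particles at $p$. By K\"onig's theorem on regular bipartite graphs, a state is a sum of $r$ generators. Any two states are joined by a domain, since $H_1(S^3)=0$.

The next symmetry is known (compare \cite{Sa}).
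\begin{lemma}\label{l:sym}
For any two domains, $n_{c(D)}(D')=n_{c(D')}(D)$.
\end{lemma}
\begin{proof}
Orient the curves and let $\varepsilon_p$ be the intersection sign. Let $\bar a(p)$ be the average multiplicity of $\partial_\alpha D$ on the two $\alpha$-edges at $p$, and define $\bar b'(p)$ likewise from $\partial_\beta D'$. Summation by parts along the $\alpha$-curves turns the left side into $\sum_p\varepsilon_p\bar a(p)\bar b'(p)$. Summation by parts along the $\beta$-curves turns the right side into the same sum.
\end{proof}

\begin{proposition}[Gradings of states]\label{p:gr}
There are unique functions $M,A_i$ on states of level $r$ such that $M(rx)=r^2M(x)$ and $A_i(rx)=rA_i(x)$ for all generators $x$, and
\begin{equation}\label{grading}
\begin{aligned}
M(m)-M(m')&=(n_m+n_{m'}+re-2rn_w)(D),\\
A_i(m)-A_i(m')&=(n_{z_i}-n_{w_i})(D)
\end{aligned}
\end{equation}
for every domain $D$ from $m$ to $m'$.
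\end{proposition}
\begin{proof}
Two choices of $D$ differ by a combination of components of $\Sigma\setminus\alpha$ and $\Sigma\setminus\beta$. A component with $j$ boundary circles has $n_m=rj/2$, $e=2-j$ and $n_w=1$, and it has $n_{z_i}=n_{w_i}$. So the right sides do not depend on $D$. They are additive under composition of domains, by Lemma \ref{l:sym}. On the states $rx$ they are $r^2$ and $r$ times the expressions in (H1).
\end{proof}

\begin{definition}[Heegaard state sum]\label{d:Z}
\[
Z_N(\HH)=\sum_{m\text{ of level }r}\xi^{-2M(m)}\,t^{A(m)}\,\frac{([r]!)^d}{\prod_p[m_p]!}.
\]
\end{definition}
The last factor is a product of quantum multinomial coefficients, one for each $\alpha$-curve. The state $rx$ contributes $q^{-M(x)}t^{rA(x)}$. The sum $Z_2$ is the Euler characteristic of the link Floer complex.

\begin{example}
The genus one diagram of the right-handed trefoil has three intersection points. If they carry $a,b,c$ particles, in decreasing order of Alexander grading, its two bigons give $M=-r^2+r(a-c)+ac/2$. Hence
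\[
Z_N=\sum_{a+b+c=r}\xi^{2r^2-2r(a-c)-ac}\,t^{a-c}\frac{[r]!}{[a]!\,[b]!\,[c]!}.
\]
\end{example}

\section{The Lagrangian intersection}\label{s:lag}

Replace one curve $\gamma\in\alpha$ by $r$ copies. A \emph{lift} $\hat m$ of a state $m$ places the $r$ particles of $\gamma$ on distinct copies. Cut the annulus around $\gamma$ along the marked arc, and draw it as a horizontal strip with the copies numbered upwards. If $x_k$ is the abscissa of the particle on the $k$-th copy, put $I(\hat m)=\sum_{k>l}\sgn(x_k-x_l)$. The usual count of inversions gives
\begin{equation}\label{inversions}
\sum_{\hat m}\xi^{\pm I(\hat m)}=\frac{[r]!}{\prod_{p\in\gamma}[m_p]!}.
\end{equation}

\begin{lemma}\label{l:cable}
Let $\hat D$ go from $\hat m$ to $\hat m'$, and let $D$ be obtained by collapsing the strip. Then $e(\hat D)=e(D)$ and
\[
(n_{\hat m}+n_{\hat m'}-n_{O_\gamma})(\hat D)=(n_m+n_{m'})(D)+\tfrac12\big(I(\hat m)-I(\hat m')\big).
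\]
The same holds for $\gamma\in\beta$, with $-I$ in place of $I$.
\end{lemma}
\begin{proof}
The regions inside the strip are rectangles, which have Euler measure zero. At abscissa $u$, the upward jump of $\hat D$ across the $l$-th copy is
\[
a_l(u)=h_l+\tfrac12\big(\sgn(u-x_l)-\sgn(u-x'_l)\big),
\]
where $h_l$ is the jump at the marked arc. At a point of the $k$-th copy, the multiplicity of $\hat D$ exceeds that of $D$ by $\frac12\sum_l\sgn(k-l)a_l(u)$.

Sum this over $u=x_k$, $u=x'_k$ and all $k$. The terms involving both $x$ and $x'$ cancel on exchanging $k$ and $l$. What remains is $\sum_l(r+1-2l)h_l+\frac12(I(\hat m)-I(\hat m'))$, and the first sum is $n_{O_\gamma}(\hat D)$. For a $\beta$-curve the signs of the two $\sgn$ terms in $a_l$ are reversed.
\end{proof}

\begin{proposition}\label{p:lag}
The terms of \eqref{pairing} do not depend on the Whitney discs, and
\[
Z_N(\HH)=q^{-M(x)}t^{rA(x)}\big((1-q)^r/N\big)^d\langle\T_\alpha,\T_\beta\rangle.
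\]
\end{proposition}
\begin{proof}
Apply the lemma to all $\alpha$-curves and then to all $\beta$-curves. A point $\hat y\in\T_\alpha\cap\T_\beta$ lies over a state $m$. Put $\hat M(\hat y)=M(m)+\frac12(I_\alpha-I_\beta)$, where $I_\alpha,I_\beta$ are the sums of the numbers $I$ in the two stages. For a Whitney disc $\varphi$ from $\hat y$ to $\hat x$, with domain $\hat D$,
\[
\hat M(\hat y)-\hat M(\hat x)=(n_{\hat y}+n_{\hat x}+re-2rn_w-n_O)(\hat D).
\]
The formulas of Lipshitz \cite{Li} and Rasmussen \cite{Ra} for the Maslov index state that
\begin{equation}\label{index}
\mu(\varphi)=(n_{\hat y}+n_{\hat x}+e)(\hat D),\qquad \varphi\cdot\DD=\mu(\varphi)-2e(\hat D).
\end{equation}
So $(n_{\hat y}+n_{\hat x}+re)(\hat D)=\varphi\cdot\DD+Ne(\hat D)$, and $\xi^{-2Ne(\hat D)}=(-1)^{\mu(\varphi)-\varphi\cdot\DD}$. Also $(-1)^{\mu(\varphi)}=\varepsilon(\hat y)\varepsilon(\hat x)$. Hence the term of $\hat y$ in \eqref{pairing} is
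\[
\xi^{-2\hat M(\hat y)+2\hat M(\hat x)}\,t^{A(m)-rA(x)},
\]
which does not involve $\varphi$.

By \eqref{inversions}, the first stage contributes the multinomial factor of $Z_N$. In the second stage the particles are at distinct points, so each $\beta$-curve contributes $[r]!$. Finally $\hat M(\hat x)=r^2M(x)+dr(r-1)/4$, and $\xi^{r(r-1)/2}[r]!=N/(1-q)^r$.
\end{proof}

\section{Invariance under Heegaard moves}\label{s:inv}

\begin{proposition}\label{p:inv}
The quotient $Z_N(\HH)/\prod_i\kappa(t_i)^{n_i-1}$ depends only on $L$.
\end{proposition}
\begin{proof}
We check the moves of (H2). For each move we show that the old states keep their relative gradings. By (H3) they then keep their absolute gradings, since a diagram with a state has a generator. The roles of $\alpha$ and $\beta$ are symmetric.

\emph{Isotopy.} A finger move creates two points $p,p'$, joined by a small bigon from $p$ to $p'$. It does not change the terms of \eqref{grading} for states which avoid these points. Now fix the multiplicities elsewhere, with $m_p+m_{p'}=k\geq1$. Moving a particle from $p'$ to $p$ preserves $A$ and raises $M$ by $k/2+r/2$. These states therefore contribute a multiple of $\sum_u{k\brack u}\xi^{-u(k+r)}$. This sum vanishes: in \eqref{bin} with $\theta=-(k+r)/2$, the last factor is $\xi^{-N/2}+\xi^{N/2}=0$.

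\emph{Handleslide.} Slide $\alpha_1$ over $\alpha_2$ along an arc which, after an isotopy, misses $\beta$. The new curve $\alpha_1'$ bounds a thin pair of pants $P$ with $\alpha_1$ and $\alpha_2$. The points of $\alpha_1\cap\beta$ persist, and each $p\in\alpha_2\cap\beta$ acquires a neighbour on $\alpha'_1$.

Consider states with $v_p$ particles at $p$ and $u_p$ at its neighbour. Fix the sums $m_p=u_p+v_p$ and all other multiplicities. Then $k=\sum u_p\le r$ is fixed, because $\sum m_p=r+k$. Any two such states are joined by rectangles in the strip between $\alpha_2$ and $\alpha_1'$. Order the points along this strip. By \eqref{planar}, $A$ is constant and
\[
2M=\pm\sum_{p<p'}(v_pu_{p'}-u_pv_{p'})+\text{constant}.
\]
By \eqref{vdm} these states contribute a multiple of ${r+k\brack k}$, which is zero unless $k=0$.

The states with $k=0$ are the old states. A domain between two of them is converted to a domain of the new diagram by adding $hP$, for some $h\in\Z$, and thin rectangles along $\alpha_1$. This lowers $e$ by $h$ and raises $n_p$ by $h/2$ for $p\in\alpha_2$. The multiplicities at the other particles and at the basepoints do not change. So $M(m)-M(m')$ changes by $2r\cdot h/2-rh=0$.

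\emph{Genus stabilisation.} Every state has $r$ particles at the new point. If $D$ has multiplicity $h$ there, then $n_m+n_{m'}$ rises by $2rh$ and $e$ falls by $2h$. The multinomial factor is unchanged.

\emph{Basepoint stabilisation.} First put all $r$ new particles at $y^+$. If $D$ has multiplicity $h$ near $z^0$, then $n_m+n_{m'}$ rises by $2rh$ and $n_w$ rises by $h$, so the gradings are preserved. Moving a particle from $y^+$ to $y^-$ lowers $M$ by $r$ and $A_i$ by $1$. So $Z_N$ is multiplied by $\sum_j{r\brack j}\xi^{2rj}t_i^{-j}=\kappa(t_i)$.
\end{proof}

\section{Topological model for the coloured Alexander invariants}\label{s:model}

By Propositions \ref{p:lag} and \ref{p:inv}, Theorem \ref{main} follows once we prove
\begin{equation}\label{goal}
Z_N(\HH)=\Phi_N(L)\,\kappa(t_1)^{n_1-1}\prod_{i\ge2}t_i^{r/2}\kappa(t_i)^{n_i}
\end{equation}
for one diagram of $L$. We choose a planar diagram and reduce its state sum to that of Lemma \ref{l:rt}.

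\subsection{Step 1: A planar diagram}
Take a grid diagram of $L$ of size $n=\sum n_i$, with $\alpha_i=\{y=i\}$ and $\beta_j=\{x=j\}$ for $0\le i,j<n$, and with basepoints at centres of cells. After a cyclic permutation, the top right cell contains a point $w^0\in w_1$. In the square $(0,n)^2$, the link consists of vertical segments from $w$ to $z$, passing over horizontal segments from $z$ to $w$. We call these segments columns and rows.

For $i=n-1,\dots,1$, slide $\alpha_i$ over $\alpha_{i-1}$ using a band around $\beta_0$. Do the same for the $\beta$-curves, using bands around $\alpha_0$. Now $\alpha_0$ and $\beta_0$ meet only each other, and we destabilise. This gives a genus zero diagram $\HH'$, whose curves are long rectangles around the first $n-1$ rows and columns.

Shrink the rectangles to the boundaries of square neighbourhoods of the segments, of radius $\epsilon$ for rows and $2\epsilon$ for columns. Call the result $\HH$. It has four intersection points near each crossing of $L$. It has two near each corner of $L$, except for the three corners on the last row and column, where it has none.

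\subsection{Step 2: The gradings}
Put $c=m-r(w-w^0)$. We claim that, in both $\HH'$ and $\HH$,
\begin{equation}\label{closed}
\begin{aligned}
M(m)&=\tfrac14\sigma(c,c)-\tfrac12r^2(n-1),\\
A_i(m)&=\tfrac14\sigma\big(m-\tfrac r2(z+w),\,z_i-w_i\big)-\tfrac r2(n_i-1).
\end{aligned}
\end{equation}

Choose a domain $D$ from $m$ to $m'$ which vanishes at infinity, and hence at $w^0$. Then $C(D)$ is $m-m'$ plus a pair of vertices for each short side of each rectangle. Suppose that $D$ jumps by $h$ on entering a rectangle through a short side. This side contributes $h/2$ to $e(D)$. Under $\sigma$, its two vertices pair to $h$ with each particle on that rectangle, to $2h$ with each of the two basepoints inside it, and to $0$ with all other particles and basepoints.

By \eqref{planar}, the side contributes $\frac14(2rh-4rh)+rh/2=0$ to $M(m)-M(m')$, and $0$ to $A_i(m)-A_i(m')$. The remaining part $m-m'$ of $C(D)$ gives \eqref{closed} up to constants.

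Let $x$ be the grid generator formed by the north-east corners of the cells containing $w$. The grading formulas of \cite{MOST}, rewritten with $\sigma$, give
\[
M(x)=1-n,\qquad A_i(x)=\tfrac14\sigma\big(x-\tfrac12(z+w),z_i-w_i\big)-\tfrac12(n_i-1).
\]
This generator survives in $\HH'$. It loses only its point at the origin, which pairs to zero with $z_i-w_i$. For $m=rx$ we have $\sigma(c,c)=-2r^2(n-1)$, so the constants are correct in $\HH'$. The generators of $\HH$ come from generators of $\HH'$ which survive the shrinking. So the constants are correct in $\HH$ too.

Now put $\Lambda=\sum_i\lambda_i(z_i-w_i)$ and $\nu=c-\Lambda/2$. Since $\sigma(w^0,\Lambda)=-\lambda_1$, the exponent of $\xi$ in the weight of $m$ is
\begin{equation}\label{exponent}
-2M+2\sum\lambda_iA_i=-\tfrac12\sigma(\nu,\nu)+B+r^2(n-1)+\tfrac r2\lambda_1-r\sum\lambda_i(n_i-1),
\end{equation}
where $B=\frac18\sigma(\Lambda,\Lambda)-\frac r4\sigma(z-w,\Lambda)$. It is convenient to place $r$ extra particles at $w^0$. Then $\nu$ consists of the particles, a mass $\lambda/2-r$ at each point of $w$, and a mass $-\lambda/2$ at each point of $z$, where $\lambda$ is the colour there. Its total mass along each row and each column is zero.

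\subsection{Step 3: Summing along the rows}
Consider one of the first $n-1$ rows, of colour $\lambda$. Each point $p$ where it meets $\beta$ gives two intersection points, with $u_p$ particles above the row and $v_p$ below. Fix the sums $u_p+v_p$ and put $U=\sum u_p$. The only part of \eqref{exponent} which varies comes from pairs within this row. It equals
\[
-\sum_{p<p'}(v_pu_{p'}-u_pv_{p'})\pm(2U-r)(r-\lambda).
\]
By \eqref{vdm} and \eqref{root}, summing over the $u_p$ gives the factor
\begin{equation}\label{rowfactor}
\sum_{U=0}^r\xi^{(2U-r)(r-\lambda)}=\xi^{-r^2}t^{r/2}\kappa(t),\qquad t=\xi^{2\lambda}.
\end{equation}
After this summation the particles lie on the rows themselves.

\subsection{Step 4: Summing along the columns}
Let $k$ be the total number of particles at a crossing. Label each part of a column by the number of particles after it, and each part of a row by the number of particles before it. The two labels at a corner agree: a corner with label $a$ carries $a$ particles if it is in $z$, and $r-a$ if it is in $w$. The edge through $w^0$ has label $0$. So the possible distributions of particles among crossings and corners are exactly the labellings of Lemma \ref{l:rt}.

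Consider one of the first $n-1$ columns, of colour $\lambda$, with $\eta=1$ if it points up and $\eta=-1$ otherwise. At each of its crossings and corners, let $f$ be the number of particles on the right minus the number on the left. Pairs within this column contribute $-\eta\sum f\theta$ to $-\frac12\sigma(\nu,\nu)$. Here
\[
\theta=\tfrac12(\text{particles before}-\text{after})+(\text{basepoint mass before}-\text{after}),
\]
counting only other rows. Thus $\theta$ equals $\lambda-\frac12(r+a+a')$ at a crossing, $\frac12(\lambda-a)$ at the corner in $w$, and $\frac12(\lambda-a-r)$ at the corner in $z$.

By \eqref{bin}, summing over the two sides at a crossing gives
\begin{equation}\label{colfactor}
\prod_{j=a'}^{a-1}\big(\xi^{\lambda-j-N/2}+\xi^{-\lambda+j+N/2}\big)=\xi^{-kN/2}\prod_{j=a'}^{a-1}\{\lambda-j\}.
\end{equation}
At a corner, all particles lie on the side of the adjacent row. So $-\eta f$ is $\tau$ times their number, where $\tau=1$ for a left turn and $\tau=-1$ for a right turn.

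The remaining factorials can be grouped by rows. By \eqref{root}, the multinomial coefficient of a row is the product of ${b'\brack k}$ over its crossings.

\subsection{Step 5: Localising the quadratic form}
All particles now lie at crossings and corners. For chains $\nu,\nu'$ on these points with zero row and column sums, group the pairs $(P,P')$ by the point $Q$ in the column of $P$ and the row of $P'$:
\[
\sigma(\nu,\nu')=\sum_Q(\nu\text{ above }Q-\nu\text{ below }Q)\,(\nu'\text{ left of }Q-\nu'\text{ right of }Q).
\]
A term vanishes unless $Q$ lies on both segments, that is, unless it is a crossing or a corner.

For $\sigma(\nu,\nu)$, a crossing gives $-sXY$, and a corner gives $\pm\tau(\lambda/2-a)^2$, with sign $+$ in $w$ and $-$ in $z$. For $\sigma(\Lambda,\Lambda)$ the corresponding values are $-4s\lambda\mu$ and $\pm\tau\lambda^2$. Polarising the latter gives $\sigma(z-w,\Lambda)$. The contributions to \eqref{exponent} are therefore:
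\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
&\text{crossing}&\text{corner in }w&\text{corner in }z\\\hline
-\frac12\sigma(\nu,\nu)&\frac s2XY&-\frac\tau2(\frac\lambda2-a)^2&\frac\tau2(\frac\lambda2-a)^2\\
B&-\frac s2(\lambda\mu-r\lambda-r\mu)&\tau(\frac{\lambda^2}8-\frac{r\lambda}4)&-\tau(\frac{\lambda^2}8-\frac{r\lambda}4)\\
\text{Step 4}&\text{see \eqref{colfactor}}&\frac\tau2(r-a)(\lambda-a)&\frac\tau2a(\lambda-a-r)
\end{array}
\]
Each of the last two columns sums to $\tau r(\lambda-2a)/4$, and these terms add up to $r\Theta$. The only exception is $w^0$, where $\tau=-1$, $a=0$ and the entry from Step 4 is absent. So the corners contribute $r\Theta+r\lambda_1/2$.

\subsection{Step 6: Proof of the topological model}
The crossing terms are those of Lemma \ref{l:rt} and \eqref{frame}. The two terms $r\lambda_1/2$, from Step 5 and from \eqref{exponent}, give the factor $\xi^{r\lambda_1}$ of that lemma. Including the $n-1$ factors \eqref{rowfactor}, we obtain
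\[
Z_N(\HH)=\Phi_N(L)\,\xi^{r^2(n-1)}\prod_it_i^{-r(n_i-1)/2}\prod_i\big(\xi^{-r^2}t_i^{r/2}\kappa(t_i)\big)^{n_i-\delta_{i1}}.
\]
This is \eqref{goal}, and Theorem \ref{main} is proved.\qed

\section{The Thurston norm}\label{s:norm}

Let $\XX$ be the exterior of $L$, with meridians $\mu_i$. Two meridians divide each boundary torus into two annuli. This gives $\partial\XX=R_-\cup R_+$. Sutured Heegaard diagrams of $\XX$ are the diagrams of $L$ with all $n_i=1$.

Let $\phi$ be an integral class with all $\phi(\mu_i)\ne0$. Let $S$ be a dual oriented surface without closed components, whose boundary on each torus consists of parallel, coherently oriented essential curves. We may assume that $\partial S$ crosses each chosen meridian $|\phi(\mu_i)|$ times. Put $k=-\chi(S)+\sum_i|\phi(\mu_i)|$.

\begin{lemma}[A diagram adapted to $S$]\label{l:S}
There is a diagram with all $n_i=1$, and a set $\Pi$ of $k$ intersection points no two of which lie on the same curve, such that
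\[
\phi\big(A(m)-A(m')\big)=\pm\big(m(\Pi)-m'(\Pi)\big)
\]
for states of any level. The sign does not depend on $S$ or $\phi$. If $S$ is a fibre, we can take $d=k$.
\end{lemma}
\begin{proof}
The set $\partial S\cap R_-$ consists of $\sum|\phi(\mu_i)|$ arcs, and every component of $S$ meets both $R_-$ and $R_+$. So $S$ is built from a collar of these arcs by attaching $k$ one-handles. Let $c_j$ be their cores, extended to $R_-$, and $c_j^*$ their cocores, which end on $R_+$.

Remove a bicollar $S\times(-1,1)$, parametrised in the positive normal direction. This leaves a sutured manifold $\XX'$ with
\[
R'_-=(R_-\cap\XX')\cup(S\times\{1\}),\qquad R'_+=(R_+\cap\XX')\cup(S\times\{-1\}).
\]
Each of its components meets both $R'_\pm$, so it has a Heegaard splitting $U'_-\cup U'_+$ \cite{J1}. Here $U'_\pm$ is a collar of $R'_\pm$ with one-handles attached. If $S$ is a fibre, then $\XX'$ is a product and no handles are needed. Attach an external collar to $\XX$ and put
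\[
U_-=(R_-\times I)\cup(S\times[0,1])\cup U'_-,\qquad U_+=(R_+\times I)\cup(S\times[-1,0])\cup U'_+.
\]
Cut $U_-$ along the cocore discs of $U'_-$ and along the discs $c_j^*\times[0,1]$, extended through the collar of $R'_-$. What remains is a collar of $R_-$. The same holds for $U_+$, using the discs $c_j\times[-1,0]$. So the boundaries of these discs form a Heegaard diagram of $\XX$. Its surface contains $S\times\{0\}$, and the intersection points there form the set $\Pi=\{c_j\cap c_j^*\}$.

If $D$ goes from $m$ to $m'$, then $A(m)-A(m')$ is the class of $\partial D$ in $H_1(\XX)$, up to a fixed sign. Push $\partial_\alpha D$ into $U_-$ and $\partial_\beta D$ into $U_+$, keeping the corners fixed. The resulting cycle crosses $S\times\{0\}$ only at the points $p\in\Pi$, with multiplicities $m_p-m'_p$ up to a fixed sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thurston}]
For diagrams with all $n_i=1$, formula \eqref{goal} reads $Z_N=\Omega_N\prod_it_i^{r/2}\kappa(t_i)$. Widths add under products, so
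\[
\wid_\phi Z_N=\wid_\phi\Omega_N+r\sum|\phi(\mu_i)|.
\]
By continuity and homogeneity, it suffices to prove the inequality for integral $\phi$ with all $\phi(\mu_i)\neq0$. We can take $S$ as above and norm-minimising. Indeed, closed components are trivial in $H_2(\XX,\partial\XX)$, and the boundary can be normalised by adding discs and annuli. Since $0\le m(\Pi)\le rk$, the lemma gives $\wid_\phi Z_N\le rk$. Hence $\wid_\phi\Omega_N\le-r\chi(S)\le r\|\phi\|_T$.

If $S$ is a fibre, then $\Pi$ is a generator $x$, and $rx$ is the only state with $m(\Pi)=rk$. So $q^{-M(x)}t^{rA(x)}$ is the unique extreme term of $Z_N$ in one of the directions $\pm\phi$. The surface $-S$ gives the same conclusion in the other direction. The two diagrams do not depend on $N$, so $\wid_\phi Z_N=r\wid_\phi Z_2$.

Now $\Omega_2$ is the multivariable Alexander polynomial \cite{OS}, whose width is $\|\phi\|_T$ on fibred classes \cite{Mc}. This proves equality on a dense subset of the cone, and hence on all of it. The extreme coefficients of $\kappa$ are powers of $q$, so the same is true of the extreme coefficients of $\Omega_N$.

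Finally, the width is the sum of the values at $\phi$ and $-\phi$ of the support function of the Newton polytope. These two functions of $\phi$ are convex, and their sum is linear on the cone. So both are linear there, and the maximising vertex is unique and constant on the open cone.
\end{proof}

\section{Globalisation of the model}\label{s:glob}

\subsection{A series independent of $N$}
Fix a doubly pointed diagram of a knot $K$ and a generator $x=\{p_1,\dots,p_d\}$, numbered so that $p_i\in\alpha_i\cap\beta_i$. Let $\mathcal E$ be the set of the other intersection points. View $p\in\mathcal E\cap\alpha_i\cap\beta_j$ as a directed edge from $i$ to $j$.

A \emph{circulation} is a function $f\colon\mathcal E\to\N$ whose sums on $\alpha_i$ and $\beta_i$ have a common value $k_i(f)$, for each $i$. Every circulation is a sum of simple cycles. Put $c_f=f-\sum k_i(f)p_i$. The states of level $r$ are the chains $rx+c_f$ with all $k_i(f)\le r$.

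Let $D_f$ be the unique domain with corner chain $c_f$ and $n_w(D_f)=0$. It is linear in $f$. Put
\[
Q(f)=n_{c_f}(D_f),\qquad\rho(f)=(2n_x+e)(D_f),\qquad a(f)=n_z(D_f).
\]
By \eqref{grading},
\begin{equation}\label{Mf}
M(rx+c_f)=r^2M(x)+r\rho(f)+Q(f),\qquad A(rx+c_f)=rA(x)+a(f).
\end{equation}
Define $\omega(f)=\rho(f)-Q(f)-\frac14\big(\sum k_i(f)^2-\sum f_p^2\big)$. Its polarisation $b(f,g)=\omega(f+g)-\omega(f)-\omega(g)$ is bilinear, and $\omega(f)=\rho(f)+\frac12b(f,f)$.

\begin{lemma}\label{l:int}
The functions $b$, $\omega$ and $2\rho$ take integer values. If $f$ is a union of $j$ vertex-disjoint simple cycles, then $\omega(f)\equiv j\pmod 2$.
\end{lemma}
\begin{proof}
The number $4n_p(D)$ is the sum of four multiplicities, and $c(D)_p$ is their alternating sum. So they have the same parity. Write $u=\sum k_i(f)k_i(g)$ and $v=\sum f_pg_p$. Then $2n_{c_f}(D_g)\equiv\frac12(u+v)$ modulo $\Z$. By Lemma \ref{l:sym}, $b(f,g)=-2n_{c_f}(D_g)-\frac12(u-v)$, which is an integer.

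If $f$ is a union of $j$ disjoint cycles, then $x'=x+c_f$ is a generator and
\[
\omega(f)=4n_x(D_f)-(n_x+n_{x'}-e)(D_f).
\]
The first term is an integer with the parity of $\sum k_i(f)$. By \eqref{index}, the second is an integer with the parity of the intersection of a Whitney disc with the diagonal. That is the parity of the permutation defined by $f$, namely $\sum k_i(f)-j$. Thus $\omega(f)\equiv j$.

In particular $\omega$ is integral on simple cycles, and hence on all circulations. Finally, $2\rho(f)=2\omega(f)-b(f,f)$.
\end{proof}

From now on $q$ is a variable unless specified. Let $(k)_q!=\prod_{j=1}^k\frac{q^j-1}{q-1}$ and $C_q(f)=\prod_i(k_i(f))_q!\big/\prod_p(f_p)_q!$. With one variable $y_p$ for each $p\in\mathcal E$, define
\begin{equation}\label{G}
G(q,y)=\sum_f(-1)^{2\rho(f)}q^{\omega(f)}C_q(f)\,y^f\in\Z[q^{\pm1}][[y]].
\end{equation}
Integer circulations form a direct summand of $\Z^{\mathcal E}$. So we can write $a(f)=\sum a_pf_p$ and $(-1)^{2\rho(f)}=\prod s_p^{f_p}$, with $a_p\in\Z$ and $s_p=\pm1$. The substitution $y=t^a$ means $y_p=t^{a_p}$.

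Let $G^{<N}$ be the polynomial formed by the terms with all $k_i(f)<N$. We have
\[
\frac{([r]!)^d}{\prod[m_p]!}=\xi^{-\frac12(\sum k_i(f)^2-\sum f_p^2)}\,C_{\xi^2}(f)
\]
for $m=rx+c_f$, by \eqref{root}. Hence \eqref{Mf} and \eqref{goal} give
\begin{equation}\label{trunc}
G^{<N}(\xi^2,t^a)=\xi^{2M(x)}t^{-rA(x)}\Phi_N(K;t).
\end{equation}

Let $Y_{ij}=\sum s_py_p$, summed over the edges from $i$ to $j$, and put $P(y)=\det(I-Y)$. MacMahon's master theorem states that $G(1,y)=1/P(y)$. Expanding the determinant in cycles and using Lemma \ref{l:int}, we get $P(y)=G^{<2}(-1,y)$. Therefore
\begin{equation}\label{P}
P(t^a)=(-1)^{M(x)}t^{-A(x)}\Delta_K(t).
\end{equation}

\subsection{Roots of unity}
\begin{proof}[Proof of Theorem \ref{global}(a)]
Let $q=\xi^2$, and write $f=f'+Nf''$ with $0\le f'_p<N$. The number $C_q(f)$ is a product of Gaussian multinomial coefficients over the $\alpha$-curves, and also over the $\beta$-curves. By the $q$-Lucas theorem it vanishes unless $f'$ has sum less than $N$ on every curve. In that case $f'$ and $f''$ are circulations, and $C_q(f)=C_q(f')C_1(f'')$. Moreover,
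\[
\omega(f)=\omega(f')+N\big(b(f',f'')+\omega(f'')\big)+\tbinom N2b(f'',f'').
\]
We have $q^{\binom N2}=(-1)^{N-1}$ and $b(f'',f'')\equiv2\rho(f'')\pmod2$. So the sign and the power of $q$ attached to $f$ are those attached to $f'$, multiplied by $(-1)^{2\rho(f'')}$. Summing over $f'$ and $f''$ gives
\begin{equation}\label{frob}
G(\xi^2,y)\,P(y^N)=G^{<N}(\xi^2,y).
\end{equation}
Now apply \eqref{trunc} and \eqref{P}.
\end{proof}

\subsection{The coloured Jones polynomials}
\begin{proof}[Proof of Theorem \ref{global}(b)]
Write $G(1+h,y)=\sum_kh^kG_k(y)$, with $G_k\in\Z[[y]]$. Each coefficient in $h$ of $\log\frac{q^j-1}{jh}$ is a polynomial in $j$. It follows that each coefficient of $q^{\omega(f)}C_q(f)/C_1(f)$ is a polynomial in $f$. So $G_k$ is obtained from $1/P$ by applying a rational polynomial in the operators $y_p\partial_{y_p}$. Since $G_k$ has integer coefficients, it lies in $\Z[y,P^{-1}]$. By \eqref{P}, $R_k\in\Z[t^{\pm1},\Delta_K^{-1}]$.

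Fix $\lambda\in\N$ and a prime $N>\lambda$. Sending $\xi^2$ to $q=1+h$ identifies $\Z[\xi^2]/(N)$ with $\mathcal R=\mathbb F_N[h]/(h^{N-1})$. Reducing \eqref{frob} gives an identity in the subring $\mathcal R[y,P^{-1}]$ of $\mathcal R[[y]]$.

We may substitute $y_p=q^{\lambda a_p}$ in this identity, because $\Delta_K(q^\lambda)$ is a unit of $\mathcal R$. As $q^N=1$ and $\Delta_K(1)=1$, equations \eqref{trunc}, \eqref{P} and \eqref{jones} give
\[
\sum_kh^kR_k(q^\lambda)\equiv J_{\lambda+1}(K;q)\pmod{N,\ h^{N-1}}.
\]
Both sides lie in $\Z[[h]]$ and do not depend on $N$. Every coefficient of their difference is thus divisible by all large primes, and so it is zero.

These values determine the $R_k$. Indeed, for a nonzero rational function regular at $t=1$, the order in $h$ of its value at $q^\lambda$, $\lambda\geq1$, is its order at $t=1$, with leading coefficient a multiple of a power of $\lambda$. More generally, the coefficient of $h^j$ in $\sum h^kR_k(e^{u})$ at $u=\lambda\log(1+h)$ is a polynomial in $\lambda$, and these polynomials determine the Taylor series in $h$ and $u$. So our series is the expansion of \cite{Ro}, whose usual variable is $qt$.
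\end{proof}

\subsection{Fibred knots}
\begin{proof}[Proof of Theorem \ref{global}(c)]
Apply Lemma \ref{l:S} to the fibre, with one of its two orientations. This gives a diagram with a generator $x$ such that $A(x')>A(x)$ for every other generator $x'$. Each simple cycle $f$ defines such a generator $x+c_f$, so $a(f)\ge1$.

There are finitely many simple cycles, and every circulation is a sum of them. Hence only finitely many circulations have any given value of $a$, and that value is nonnegative. It follows that
\[
F(q,t)=(-q)^{-M(x)}t^{-A(x)}\sum_f(-1)^{2\rho(f)}q^{\omega(f)}C_q(f)\,t^{a(f)}\in\Z[q^{\pm1}]((t)).
\]
On series supported on circulations, the substitution is a ring homomorphism. It commutes with evaluation at roots of unity and with expansion at $q=1$. So (a) and (b) hold for $F$. A Laurent polynomial in $q$ is determined by its expansion at $q=1$, so (b) also shows that $F$ depends only on $K$.
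\end{proof}

\begin{thebibliography}{99}
\bibitem{ADO} Y. Akutsu, T. Deguchi, T. Ohtsuki, \emph{Invariants of colored links}, J. Knot Theory Ramifications 1 (1992).
\bibitem{A1} C. Anghel, \emph{A topological model for the coloured Alexander invariants}, arXiv preprint (2019).
\bibitem{A2} C. Anghel, \emph{Coloured Jones and Alexander polynomials as topological intersections of cycles in configuration spaces}, Adv. Math. 459 (2024).
\bibitem{A3} C. Anghel, \emph{$U_q(sl(2))$-quantum invariants unified via intersections of embedded Lagrangians}, arXiv:2010.05890.
\bibitem{A4} C. Anghel, \emph{Geometric universal Jones invariant from configurations on ovals in the disc}, arXiv:2401.17245.
\bibitem{AJ} C. Anghel, A. Juh\'asz, \emph{Quantum braid Floer homology}, arXiv:2601.08805.
\bibitem{Big} S. Bigelow, \emph{A homological definition of the Jones polynomial}, Geom. Topol. Monogr. 4 (2002).
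\bibitem{CGP1} F. Costantino, N. Geer, B. Patureau-Mirand, \emph{Quantum invariants of 3-manifolds via link surgery presentations and non-semi-simple categories}, J. Topol. 7 (2014).
\bibitem{CGP2} F. Costantino, N. Geer, B. Patureau-Mirand, \emph{Relations between Witten--Reshetikhin--Turaev and nonsemisimple $sl(2)$ 3-manifold invariants}, Algebr. Geom. Topol. 15 (2015).
\bibitem{DM} M. De Renzi, J. Martel, \emph{Homological model for quantum representations of mapping class groups}, arXiv preprint (2022).
\bibitem{GW} S. Garoufalidis, C. Wheeler, \emph{A lift of the colored Jones polynomial of a knot}, arXiv:2603.01619.
\bibitem{GH} S. Gukov, P.-S. Hsin, H. Nakajima, S. Park, D. Pei, N. Sopenko, \emph{Rozansky--Witten geometry of Coulomb branches and logarithmic knot invariants}, J. Geom. Phys. 168 (2021).
\bibitem{GM} S. Gukov, C. Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021).
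\bibitem{Ito} T. Ito, \emph{A homological representation formula of colored Alexander invariants}, Adv. Math. 289 (2016).
\bibitem{J1} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).
\bibitem{J2} A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).
\bibitem{Ku} G. Kuperberg, \emph{Noninvolutory Hopf algebras and 3-manifold invariants}, Duke Math. J. 84 (1996).
\bibitem{Law} R. Lawrence, \emph{A functorial approach to the one-variable Jones polynomial}, J. Differential Geom. 37 (1993).
\bibitem{Li} R. Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. 10 (2006); correction, 18 (2014).
\bibitem{LN} D. L\'opez Neumann, \emph{Kuperberg invariants for balanced sutured 3-manifolds}, arXiv:1904.05786.
\bibitem{LV1} D. L\'opez Neumann, R. van der Veen, \emph{Genus bounds for twisted quantum invariants}, arXiv:2211.15010.
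\bibitem{LV2} D. L\'opez Neumann, R. van der Veen, \emph{Non-semisimple $\mathfrak{sl}_2$ quantum invariants of fibred links}, Adv. Math.
\bibitem{LV3} D. L\'opez Neumann, R. van der Veen, \emph{Top coefficients of ADO invariants are Murasugi-sum multiplicative}, arXiv:2610.08638.
\bibitem{MOS} C. Manolescu, P. Ozsv\'ath, S. Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).
\bibitem{MOST} C. Manolescu, P. Ozsv\'ath, Z. Szab\'o, D. Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. 11 (2007).
\bibitem{MW} J. Martel, S. Willetts, \emph{Unified invariant of knots from homological braid action on Verma modules}, arXiv:2112.15204.
\bibitem{Mc} C. McMullen, \emph{The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem{OSSS} P. Orland, L. San Mart\'in Su\'arez, T. Saunders-A'Court, J. Svoboda, \emph{Quantum invariants and fiberedness}, arXiv preprint (2025).
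\bibitem{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008).
\bibitem{P1} S. Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv preprint (2021).
\bibitem{P2} S. Park, \emph{Flow loops and quantum groups}, arXiv:2605.21382.
\bibitem{PS} D. Passaro, L. San Mart\'in Su\'arez, \emph{Quantum invariants indexed by fibered faces of the Thurston polytope}, arXiv:2609.12311.
\bibitem{Ra} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University (2003).
\bibitem{Ro} L. Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).
\bibitem{Sa} S. Sarkar, \emph{Maslov index formulas for Whitney $n$-gons}, J. Symplectic Geom. 9 (2011).
\bibitem{W} S. Willetts, \emph{A unification of the ADO and colored Jones polynomials of a knot}, arXiv:2003.09854.
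\bibitem{Z} I. Zemke, \emph{Link cobordisms and absolute gradings on link Floer homology}, Quantum Topol. 10 (2019).
\end{thebibliography}
\end{document}
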